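# Long-Time Tails in Three-Dimensional Fluctuating Hydrodynamics at Arbitrary Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** A proof is given of the $t^{-3/2}$ long-time tails in a three-dimensional incompressible fluid that obeys the nonlinear fluctuating Navier-Stokes equations with a wavenumber cutoff. We treat the stress autocorrelation function, the velocity autocorrelation function of a tracer, and the wavenumber-dependent memory function. No small parameter or closure assumption is used. The tails are exactly those of one-loop mode-coupling theory, with the full Green-Kubo transport coefficients in place of the bare ones. They follow from an asymptotic formula that holds for general multi-mode observables.

KEY WORDS: Long-time tails; mode coupling; fluctuating hydrodynamics; soft modes

## I. INTRODUCTION

Current correlations in a fluid at equilibrium are expected to decay as a power of time. Alder and Wainwright found such a long-time tail (LTT) in simulations [1], and it was soon explained by kinetic theory [2] and by the coupling of pairs of hydrodynamic modes [3].

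Kirkpatrick, Belitz, and Sengers [4], hereafter KBS, made this mechanism the basis of their account of generic scale invariance. They expand the incompressible fluctuating Navier-Stokes equations to second order in the nonlinearity and factorize a four-point function. In three dimensions their Eq. (2.10) for the Green-Kubo integrand of the viscosity reads

$$\delta\nu(t)\simeq \frac{7}{15}\,\frac{\Theta}{(8\pi\nu t)^{3/2}},\qquad \Theta=k_BT/\rho, \tag{1.1}$$

with $\nu$ the bare kinematic viscosity. With a cutoff $\Lambda$, the expansion parameter is $\Theta\Lambda/\nu^2$, which need not be small. Renormalization-group and effective-field-theory arguments [5,6] indicate that higher orders only renormalize $\nu$, but they do not bound what they omit.

In this paper we prove that, for every value of $\Theta\Lambda/\nu^2$,

$$\delta\nu(t)=\frac{7}{15}\,\frac{\Theta}{(8\pi\nu_R t)^{3/2}}\,[1+o(1)]\qquad(t\to\infty). \tag{1.2}$$

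For the fluid velocity $v(t)$ at the position of a tracer with any bare diffusivity $D>0$, we prove the Alder-Wainwright law

$$\langle v(t)\cdot v(0)\rangle=\frac{2\,\Theta}{[4\pi(\nu_R+D_R)t]^{3/2}}\,[1+o(1)]. \tag{1.3}$$

Here $\nu_R>\nu$ and $D_R>D$ are the exact Green-Kubo coefficients. These are the formulas predicted in Ref. [3]. What is new is that they are established for the full nonlinear dynamics.

The closest rigorous work is of two kinds.

The first kind concerns the diffusive scaling limit. Landim and Yau [7] solved the fluctuation-dissipation equation for asymmetric exclusion in $d\ge3$. Gaussian limits with renormalized coefficients were obtained for the stochastic Burgers equation [8], and for the fluctuating Navier-Stokes equations by Kotitsas, Romito, Yang, and Zhu [9], following Jin and Perkowski [10]. Logarithmic superdiffusivity has been established for two-dimensional models [11]. Such results control time integrals of current correlations. In three dimensions the LTT is a correction of relative order $t^{-1/2}$ to that integral, and it drops out of the scaling limit.

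The second kind concerns relaxation in reversible lattice gases. Janvresse, Landim, Quastel, and Yau [12] and Gu and Yang [13] obtained sharp $t^{-d/2}$ laws for local observables. Those tails are carried by a single density mode, and there is no convective nonlinearity. Tails of current correlations are also known in harmonic lattices with conservative noise [14], where the equations close.

To our knowledge, neither Eq. (1.2) nor Eq. (1.3), nor even an upper bound of order $t^{-3/2}$, has been proved before for a nonlinear fluctuating fluid.

We borrow the graded sector estimate and approximate correctors from Refs. [7,8,15], weights in the number of modes from Refs. [7,16], and the splitting into small and large wavenumbers from Nash and Schonbek [17]. All the estimates we need are proved below. The new ingredient is a closed set of inequalities for infrared moments, which allows a corrector with no known rate of convergence to yield a sharp decay law.

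The paper is laid out as follows. Section II defines the model and its thermodynamic limit. Section III contains the estimates on soft modes, and Sec. IV combines them to obtain the LTTs. Section V discusses the scope of the result.

## II. FLUCTUATING HYDRODYNAMICS

### A. Model

Consider a periodic box of side $\ell$. We write $\hat u(k)=\int dx\,e^{-ik\cdot x}u(x)$ and $\int_k=\ell^{-3}\sum_k$, which becomes $\int d^3k/(2\pi)^3$ in infinite volume. Let $\Pi(k)$ be the projection transverse to $k$ for $0<|k|\le\Lambda$, and zero otherwise. The velocity $u=\Pi u$ and the tracer position $x$ obey

$$\partial_tu+\Pi\,\nabla\cdot(uu)=\nu\nabla^2u+(-2\nu\Theta\nabla^2)^{1/2}\,\Pi\xi, \tag{2.1a}$$

$$\dot x=u(x,t)+\sqrt{2D}\,\zeta, \tag{2.1b}$$

where $\xi$ and $\zeta$ are independent standard white noises. Equation (2.1a) is Eq. (2.4) of KBS with the cutoff made explicit.

There are finitely many degrees of freedom, and the convective terms conserve energy and phase-space volume. Solutions therefore exist for all times. The Gaussian measure with covariance $\Theta\ell^3\Pi(k)$, with $x$ uniformly distributed, is stationary. With averages taken in this state, we define

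$$\delta\nu(t)=\lim_{\ell\to\infty}\frac{\langle\mathcal J(t)\mathcal J(0)\rangle}{\Theta\ell^3},\qquad \delta D(t)=\lim_{\ell\to\infty}\frac{\langle v(t)\cdot v(0)\rangle}{3}, \tag{2.2}$$

where $\mathcal J=\int dx\,u_1u_2$ and $v(t)=u(x(t),t)$.

We choose units with $\Theta=\Lambda=1$. Then $\nu$ and $D$ are arbitrary positive numbers, on which the constants $C,c$ may depend.

### B. Expansion in modes

To treat fluid and tracer together, we add a fourth component $\hat u_0(k)=e^{-ik\cdot x}$. Its basis vector is $e_0$, and we put $\Pi(k)e_0=e_0$ for all $k$. An observable with total wavevector $p$, $|p|\le1$, is expanded as

$$\sum_{n\ge1}\frac1{\sqrt{n!}}\int f_n(k_1,\dots,k_n)\cdot{:}\hat u(k_1)\otimes\cdots\otimes\hat u(k_n){:}\,. \tag{2.3}$$

The colons denote Wick ordering of the velocity factors, and the integral runs over $n-1$ independent wavevectors, with $\sum_ik_i=p$.

The kernel $f_n$ is symmetric, lies in the range of $\Pi(k_1)\otimes\cdots\otimes\Pi(k_n)$, and has at most one index $0$. We call its arguments legs, and $N$ is the operator that counts them. Note that $|k_i|\le n$ on the support of $f_n$.

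Put $\|f\|^2=\sum_n\int|f_n|^2$, with scalar product $\langle g,f\rangle$. The mean square of (2.3) is $\ell^3\|f\|^2$ if there is no tracer leg and $\|f\|^2$ if there is one. The dynamics does not mix these two sectors.

The generator of Eqs. (2.1) is

$$L=-S+A_++A_-,\qquad L^*=-S-A_+-A_-. \tag{2.4}$$

Here $S$ multiplies by the sum of $\nu k_i^2$ over velocity legs and $Dk_i^2$ for a tracer leg. The operator $A_+$ splits a leg $k$ into two legs $q$ and $q'=k-q$:

$$(A_+f)_{n+1}=\frac1{\sqrt{n+1}}\sum_{i<j}V(k_i,k_j)f_n(k_i+k_j,\dots), \tag{2.5a}$$

$$V(q,q')z=-i\,[\Pi(q)\otimes\Pi(q')]\,(k\otimes z+z\otimes k), \tag{2.5b}$$

for $z$ in the range of $\Pi(k)$. This is the part of the convective terms that raises the polynomial degree. Those terms raise the degree by at most one, change its parity, and are antisymmetric in equilibrium. Their only other part is therefore $A_-=-A_+^*$, which merges two legs.

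By the symmetry of the kernels,

$$\langle g_{n+1},A_+f_n\rangle=\frac{n\sqrt{n+1}}2\int_{k,\mathbf r}\int_q\bar g_{n+1}(q,q',\mathbf r)\cdot V(q,q')f_n(k,\mathbf r), \tag{2.6}$$

where $\mathbf r$ denotes the remaining, or spectator, legs.

Let $\sigma=1$ if $\min(|q|,|q'|)\le1$, and $\sigma=0$ otherwise. Then $|V|\le2|k|\sigma$, and in infinite volume

$$\int_q\sigma\,(1+q^{-2})\le C,\qquad\int_q\sigma\,q^{-2}q'^{-2}\le Ck^{-2}. \tag{2.7}$$

For the second bound, the unrestricted integral is $C/|k|$, which suffices for $|k|\le2$. For $|k|>2$, one of the two factors is at most $4/k^2$.

We write $\|f\|_\pm=\|S^{\pm1/2}f\|$ and $|\underline k|^2=\sum_ik_i^2$, so that $c|\underline k|^2\le S\le C|\underline k|^2$.

**Lemma 1.** *Uniformly in $p$ and in $2\pi\le\ell\le\infty$,*

$$|\langle g_{n+1},A_+f_n\rangle|\le C\sqrt n\,\|g_{n+1}\|_+\|f_n\|_+. \tag{2.8}$$

*If $m$ is real, $w_n=(n+n_*)^m$, and $n_*$ is large enough depending on $m$, then for $f$ with finitely many legs*

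$$2\,\mathrm{Re}\,\langle w_Nf,Lf\rangle\le-\|w_N^{1/2}f\|_+^2. \tag{2.9}$$

*Proof.* For $k\neq0$ we have $\int_q\sigma/(q^2+q'^2)\le C$, also in the box. The Schwarz inequality then bounds (2.6) by
$$Cn^{3/2}\,\big\|(k_1^2+k_2^2)^{1/2}g_{n+1}\big\|\,\big\||k_1|f_n\big\|.$$
By symmetry, each of these norms is at most $Cn^{-1/2}$ times the corresponding $+$ norm. This gives (2.8).

The left side of (2.9) equals
$$-2\|w_N^{1/2}f\|_+^2+2\sum_n(w_{n+1}-w_n)\,\mathrm{Re}\,\langle f_{n+1},A_+f_n\rangle.$$
Now use (2.8) and $\sqrt n\,|w_{n+1}-w_n|\le C_mn_*^{-1/2}\sqrt{w_nw_{n+1}}$. ∎

### C. Thermodynamic limit

Let $L_M$ and $\mathcal L_M$ be the compressions of $L$ to $1\le N\le M$ and to $2\le N\le M$, respectively. They are bounded uniformly in $\ell$, both in $\|\cdot\|$ and in the supremum norm, and they generate contractions in $\|\cdot\|$.

Let $f$ have finitely many legs. By (2.9), every $\|N^me^{tL_M}f\|$ is bounded uniformly in $t$, $M$, and $\ell$. Also, (2.8) and $S\le CN^2$ give $\|Lf\|\le C\|N^3f\|$.

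For $M'>M$, the difference $e^{tL_{M'}}f-e^{tL_M}f$ is driven by $A_+$ acting on the $M$-leg component. Its norm is therefore at most $C_mtM^{-m}$ for every $m$. By interpolation, the limit $M\to\infty$ exists with any weight $N^m$. We denote it by $e^{tL}f$. In the same way we define $e^{t\mathcal L}f$, where $\mathcal L$ is the compression to $N\ge2$.

In the box, this limit is the actual time evolution. Indeed, the closed generator of the stationary process agrees with $L$ on polynomials by Itô's formula, and hence on all $f$ with $\|N^3f\|<\infty$. The limit solves $\partial_t\psi=L\psi$ in that domain, where solutions are unique.

The observables in (2.2) have the two-leg kernels $J_{12}$ and $J_{a0}$, where

$$J_{ab}(q,q')=2^{-1/2}\,[\Pi(q)\otimes\Pi(q')]\,(e_a\otimes e_b+e_b\otimes e_a), \tag{2.10}$$

with $a=1,2,3$ and $b=0,\dots,3$.

At fixed $M$, their correlation functions are power series in $t$ that converge uniformly in $\ell$. Each coefficient is a finite sum of Riemann sums with bounded, compactly supported integrands. These are discontinuous only where a leg has length $0$ or $1$. That is a null set, since a leg of a state with $N\ge2$ is a nonconstant linear function of the integration variables. At $p=0$, one-leg states decouple because $V$ vanishes.

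The limits in (2.2) therefore exist, and

$$\delta\nu(t)=\langle J_{12},e^{t\mathcal L}J_{12}\rangle,\qquad\delta D(t)=\langle J_{10},e^{t\mathcal L}J_{10}\rangle\qquad(p=0). \tag{2.11}$$

For $0<|p|<1$, the same argument gives the transverse velocity correlation function $C_\perp(p,t)=\langle z,e^{tL}z\rangle$, with $z\perp p$ a unit vector. By symmetry, the one-leg part of $e^{tL}z$ is parallel to $z$. Solving for the part with $N\ge2$ by Duhamel's formula yields the memory equation (2.8a) of KBS,

$$(\partial_t+\nu p^2)C_\perp(p,t)+\int_0^td\tau\,\Sigma(p,t-\tau)\,C_\perp(p,\tau)=0, \tag{2.12a}$$

with the exact memory function

$$\Sigma(p,t)=\langle A_+z,e^{t\mathcal L}A_+z\rangle. \tag{2.12b}$$

From now on the volume is infinite.

## III. SOFT MODES

### A. Infrared moments

Fix $0<\eta\le1$ and define the weights

$$W_0=1,\qquad W_1=G=\sum_i\frac1{k_i^2},\qquad W_2=\sum_{i\ne l}\frac1{k_i^2\,(k_l^2+\eta^2)}. \tag{3.1}$$

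For $\psi(t)=e^{t\mathcal L_M}f$ with bounded $f$, and $j=0,1,2$, put

$$E_j=\langle\psi,(N+n_*)^{1-j}W_j\,\psi\rangle,\qquad F_j=\langle\psi,(N+n_*)^{1-j}W_jS\,\psi\rangle. \tag{3.2}$$

These are finite, since the kernels stay bounded and the weights are locally integrable.

**Lemma 2.** *For a suitable fixed $n_*$, and with $C$ independent of $M$, $p$, and $\eta$,*

$$\dot E_0\le-F_0,\qquad \dot E_j\le-F_j+C\sqrt{E_jF_{j-1}}\quad(j=1,2). \tag{3.3}$$

*Proof.* The first inequality is (2.9). For $j=1,2$, write $W=W_j$, $W'=W_{j-1}$, and $w_n=(n+n_*)^{1-j}$. By (2.6),

$$\dot E_j\le-2F_j+C\sum_nn^{3/2}\int\sigma\,|k|\,|\Delta_n|\,|\psi_{n+1}(q,q',\mathbf r)|\,|\psi_n(k,\mathbf r)|,$$

where $\Delta_n=w_{n+1}W(q,q',\mathbf r)-w_nW(k,\mathbf r)$.

Let $U(k;\mathbf r)=W(k,\mathbf r)-W(\mathbf r)$ be the sum of the terms in $W$ that involve the first leg. Then

$$|\Delta_n|\le|w_{n+1}-w_n|\,W(\mathbf r)+w_{n+1}\,[U(q;q',\mathbf r)+U(q';q,\mathbf r)]+w_nU(k;\mathbf r). \tag{3.4}$$

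From the symmetry of $\psi_n$, the definition (3.1), and the bounds (2.7), respectively,

$$\|U^{1/2}\psi_n\|^2\le\frac2n\|W^{1/2}\psi_n\|^2,\qquad k^2U(k;\mathbf r)\le2W'(\mathbf r),\qquad\int_q\sigma\,U(q;q',\mathbf r)\le CW'(k,\mathbf r).$$

In the first term of (3.4), $W(\mathbf r)$ is at most the full weight of either configuration. The proof of Lemma 1 therefore bounds the contribution of this term by $F_j$, if $n_*$ is large.

For the second term, the Schwarz inequality gives

$$Cw_nn^{3/2}\,\|U^{1/2}\psi_{n+1}\|\,\big\||k_1|W'^{1/2}\psi_n\big\|\le Cw_n\sqrt n\,\|W^{1/2}\psi_{n+1}\|\,\|W'^{1/2}\psi_n\|_+.$$

For the third term, use $|k|U\le(2UW')^{1/2}$ and insert $|q|^{-1}|q|$. With (2.7) we obtain

$$Cw_nn^{3/2}\,\|U^{1/2}\psi_n\|\,\big\||k_1|W'^{1/2}\psi_{n+1}\big\|\le Cw_n\sqrt n\,\|W^{1/2}\psi_n\|\,\|W'^{1/2}\psi_{n+1}\|_+.$$

Since $nw_n\le(n+n_*)^{2-j}$, the last two bounds sum over $n$ to at most $C\sqrt{E_jF_{j-1}}$. ∎

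### B. Renormalized transport coefficients

We next dress a single soft mode so that it decays at the renormalized rate, up to a small error. Let $S_R$ denote $S$ with $\nu,D$ replaced by $\nu_R,D_R$.

**Lemma 3.** *There are finite constants $\nu_R>\nu$ and $D_R>D$ with the following property. Given $m\ge0$ and $\beta>0$, for all sufficiently small $k\neq0$ there are linear maps $h_k$ and $y_k$, from the range of $\Pi(k)$ to kernels of total wavevector $k$, such that*

$$L^*\big(z+|k|\,h_kz\big)=-S_Rz+|k|\,y_kz, \tag{3.5a}$$

$$\|h_kz\|\le C_{m,\beta}|z|,\qquad\|(N+1)^{m/2}y_kz\|_-\le\beta|z|. \tag{3.5b}$$

*Both maps preserve the number of tracer legs. The kernels $h_kz$ have at least two legs, and their number of legs is bounded independently of $k$.*

*Proof.* Call $h$ regular if it has finitely many components, each of the form $[\Pi(k_1)\otimes\cdots\otimes\Pi(k_n)]\tilde h_n$, with $n\ge2$ and $\tilde h_n$ continuous and compactly supported on $\mathbb R^{3n}$. Such an $h$ can be restricted to any total wavevector. In steps (a) and (b) the total wavevector is zero.

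*(a) Approximate solutions.* Let $w_n=(n+n_*)^m$. We claim that the vectors $\mathcal L^*h$, with $h$ regular, are dense for the norm $\|w_N^{1/2}\cdot\|_-$.

Otherwise there is a $g\ne0$ with $\|w_N^{-1/2}g\|_+<\infty$ and $\langle g,\mathcal L^*h\rangle=0$ for all regular $h$. By (2.8), this extends to every $h$ with finitely many legs and $\|h\|_+<\infty$. Take for $h$ the part of $w_N^{-1}g$ with $N\le M$. Lemma 1, with exponent $-m$, gives

$$\sum_{n\le M}w_n^{-1}\|g_n\|_+^2\le C\sqrt M\,w_M^{-1}\|g_M\|_+\|g_{M+1}\|_+.$$

Without the factor $\sqrt M$, the right side is summable in $M$. It therefore tends to zero along a subsequence. Hence $g=0$, a contradiction.

Since $\|J_{ab}\|_-<\infty$ in three dimensions, we can choose regular $h_{ab}$, in the same tracer sector as $J_{ab}$, such that

$$Y_{ab}=J_{ab}+\mathcal L^*h_{ab} \tag{3.6}$$

is arbitrarily small in the weighted norm.

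*(b) The coefficients.* The identity $\|h\|_+^2=-\mathrm{Re}\,\langle h,\mathcal L^*h\rangle$ implies $\|h\|_+\le\|\mathcal L^*h\|_-$. As $\|Y_{ab}\|_-\to0$, the $h_{ab}$ therefore converge in $\|\cdot\|_+$. The limit $h^\infty_{ab}$ does not depend on the approximating sequence.

It follows that $\Gamma_{cd,ab}=\langle J_{cd},h^\infty_{ab}\rangle$ is $O(3)$ invariant. It is real, because $f(\underline k)\mapsto\overline{f(-\underline k)}$ commutes with $\mathcal L$ and fixes $J_{ab}$. For spatial indices it is symmetric within each pair. Define

$$\nu_R=\nu+\Gamma_{12,12},\qquad D_R=D+\Gamma_{10,10}. \tag{3.7}$$

For $z,z'$ in the range of $\Pi(k)$, isotropy and transversality then give

$$k_ak_c\,z_b\bar z'_d\,\Gamma_{cd,ab}=\langle z',(S_R-S)z\rangle. \tag{3.8}$$

Let $J$ be $J_{12}$ or $J_{10}$. Pairing (3.6) with $h$ shows that $\langle J,h^\infty\rangle=\|h^\infty\|_+^2$, and this is at most $\|J\|_-^2$. Pairing (3.6) with $J$ shows that $\|J\|^2=-\langle\mathcal LJ,h^\infty\rangle$, so $h^\infty\neq0$. Thus

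$$0<\nu_R-\nu\le\|J_{12}\|_-^2,\qquad0<D_R-D\le\|J_{10}\|_-^2. \tag{3.9}$$

*(c) Nonzero wavevector.* Restrict $h_{ab}$ to total wavevector $k$, and set $h_kz=i(k_a/|k|)z_bh_{ab}$. By (2.5), $A_+z=-ik_az_bJ_{ab}$.

The part of the left side of (3.5a) with $N\ge2$ is therefore $ik_az_bY_{ab}$. Its one-leg part has the matrix elements

$$-\langle z',Sz\rangle-k_ak_c\,z_b\bar z'_d\,\langle J_{cd},h_{ab}\rangle. \tag{3.10}$$

Both $Y_{ab}$ and the scalar product are now evaluated at total wavevector $k$.

The kernel $Y_{ab}$ is bounded and has bounded support. It is continuous in all its arguments except where some $|k_i|$ equals $0$ or $1$, or, for three or more legs, where some $|k_i+k_j|$ does. At total wavevector zero this is a null set.

Since $S^{-1}\le Ck_1^{-2}$ is locally integrable, dominated convergence applies as $k\to0$. The weighted norm of $Y_{ab}$ and the scalar product in (3.10) tend to their values at $k=0$.

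By (3.8), the expression (3.10) then differs from $-\langle z',S_Rz\rangle$ by an arbitrarily small multiple of $k^2|z||z'|$. On one-leg states, $\|\cdot\|_-$ is comparable to $|k|^{-1}\|\cdot\|$. This proves (3.5). ∎

### C. Products of dressed modes

We now dress a state in which all legs are soft. The weight $G$ lets us use the spectator legs to gain a small factor.

**Lemma 4.** *Fix $n\ge2$ and $\beta>0$. For all small $\epsilon$ there is a linear map $K$, defined on bounded $n$-leg kernels $\phi$ supported in $|\underline k|\le\epsilon$, with the following property. If $\|G^{-1/2}\phi\|\le1$ and $\psi$ has $N\ge2$, then*

$$|\langle K\phi,\psi\rangle|\le C'\epsilon\,\|G^{1/2}\psi\|, \tag{3.11a}$$

$$|\langle L^*(\phi+K\phi)+S_R\phi,\ \psi\rangle|\le\epsilon\,\big(\beta\|G^{1/2}\psi\|_++C'\|\psi\|_+\big). \tag{3.11b}$$

*The kernel $K\phi$ has more than $n$ legs. Its maximal number of legs, the constant $C'$, and the threshold for $\epsilon$ depend on $n$ and $\beta$, but not on $p$.*

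*Proof.* Let $\chi_k$ map one-leg states of wavevector $k$ to kernels with components $\chi_k^{(m)}(\mathbf q)$, where $\mathbf q=(q_1,\dots,q_m)$ and $\sum q_i=k$. Define $\mathcal K[\chi]\phi$ by substituting $\chi$ for each factor of the Wick product (2.3) in turn:

$$(\mathcal K[\chi]\phi)_{n-1+m}=\sqrt n\,\binom{n-1+m}{m}^{1/2}\mathrm{Sym}\big[\chi_k^{(m)}(\mathbf q)\,\phi(k,\mathbf r)\big]. \tag{3.12}$$

The binomial coefficient is at most $(m+1)^{n-1}$. Apply Lemma 3 with exponent $n-1$ and a tolerance $\beta'$, and put $K=\mathcal K[|k|h]$.

Write $\phi=G^{1/2}g$ with $\|g\|\le1$. There is at least one spectator, so $G(\mathbf r)\ge\epsilon^{-2}$ on the support of $\phi$. Therefore

$$k^2G(k,\mathbf r)=1+k^2G(\mathbf r)\le2\epsilon^2G(\mathbf r). \tag{3.13}$$

Together with (3.5b) and the Schwarz inequality, this proves (3.11a).

For (3.11b), recall that $S$ and $A_+$ act on one leg at a time, while $A_-$ acts on pairs. Collect $S_R\phi$, the terms $-(S+A_+)\phi$, and the terms of $L^*K\phi$ in which $L^*$ acts only on the legs $\mathbf q$. By (3.5a), their sum is $\mathcal K[|k|y]\phi$.

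Use (3.13) and the Schwarz inequality, first in $(m,\mathbf q)$ and then in $(k,\mathbf r)$. This gives

$$|\langle\mathcal K[|k|y]\phi,\psi\rangle|\le C\sqrt n\,\beta'\epsilon\,\|G^{1/2}\psi\|_+. \tag{3.14}$$

We choose $\beta'$ so that $C\sqrt n\,\beta'\le\beta/2$.

Four types of terms remain. Their combinatorial factors are absorbed in $C'$. We use the fact that $\int|h_k(\mathbf q)|^2|g(k,\mathbf r)|^2\le C'$, where the integral runs over all legs.

*(i) $A_-$ merges two legs of $\phi$ into a leg $k'$.* For $n=2$ the result is orthogonal to $\psi$. For $n\ge3$, integration over the support gives
$$\int_qG(q,q',\mathbf r)\le C[\epsilon+\epsilon^3G(\mathbf r)]\le C\epsilon^3G(\mathbf r).$$
The resulting kernel is bounded by $C'\epsilon^{3/2}|k'|\,G(\mathbf r)^{1/2}(\int_q|g|^2)^{1/2}$. It contributes at most $C'\epsilon^{3/2}\|G^{1/2}\psi\|_+$.

*(ii) $S$ acts on the spectators of $K\phi$.* This multiplies the kernel by at most $C\epsilon|\mathbf r|$. By (3.13), the contribution is at most $C'\epsilon^2\|G^{1/2}\psi\|_+$.

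*(iii) $A_+$ splits a spectator $r$ of $K\phi$ into $q,q'$.* Let $\mathbf r'$ be the other spectators. We have
$$r^2k^2G\le2\epsilon^2+\epsilon^4G(\mathbf r').$$
The kernel is thus bounded by $C'\sigma\,|h||g|\,[\epsilon+\epsilon^2G(\mathbf r')^{1/2}]$. Inserting $|q|^{-1}|q|$ and using (2.7), we bound the contribution by $C'(\epsilon\|\psi\|_++\epsilon^2\|G^{1/2}\psi\|_+)$.

*(iv) $A_-$ merges a spectator $r$ of $K\phi$ with any other leg, producing a leg $k'$.* With the outgoing legs fixed, there is one integration, over $r$. Let $\mathbf r''$ be the untouched spectators. Since $|k|\le\epsilon$, integration over the support gives
$$\int_rk^2G\le C[\epsilon^3+\epsilon^5G(\mathbf r'')].$$
The kernel is bounded by $C'|k'|\,[\epsilon^{3/2}+\epsilon^{5/2}G(\mathbf r'')^{1/2}]\,(\int_r|h|^2|g|^2)^{1/2}$. It contributes at most $C'(\epsilon^{3/2}\|\psi\|_++\epsilon^{5/2}\|G^{1/2}\psi\|_+)$.

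For small $\epsilon$, these bounds and (3.14) add up to (3.11b). ∎

## IV. LONG-TIME TAILS

The results of Sec. I follow from a statement about general observables.

**Theorem.** *Let $\nu,D>0$ and $n_f\ge2$. Uniformly in $|p|\le1$, and in kernels $f$ with $2\le N\le n_f$ and $|f_n|\le1$,*

$$\big\|e^{t\mathcal L}f-e^{-tS_R}f\big\|=o(t^{-3/4})\qquad(t\to\infty). \tag{4.1}$$

*For two such kernels $f$ and $g$, with the same uniformity,*

$$\langle g,e^{t\mathcal L}f\rangle=\langle g_2,e^{-tS_R}f_2\rangle+o(t^{-3/2}). \tag{4.2}$$

In the proof we write $\psi(t)=e^{t\mathcal L_M}f$ and $\psi_R(t)=e^{-tS_R}f$, with $M\ge n_f$. Constants may now depend on $n_f$, but not on $M$, $p$, or $f$.

Direct integration gives, for $s\ge1$ and $j=0,\frac12,1$,

$$\|S_R^{\,j}\psi_R(s)\|\le Cs^{-3/4-j},\qquad\|G^{1/2}\psi_R(s)\|\le Cs^{-1/4}. \tag{4.3}$$

We also have $E_0(0),E_1(0)\le C$ and $E_2(0)\le C/\eta$. For two legs, the last bound follows from $\int_qq^{-2}[(p-q)^2+\eta^2]^{-1}\le C/\eta$. For more legs, $E_2(0)$ is bounded independently of $\eta$.

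### A. Consequences of an infrared bound

Suppose that, for some $B\ge1$,

$$E_1(s)\le B\,(1+s)^{-1/2}\qquad(0\le s\le t). \tag{4.4}$$

Since $N\le G^{1/2}|\underline k|$, we have $E_0\le C\sqrt{E_1F_0}$. Lemma 2 then gives $d(1/E_0)/ds\ge c(1+s)^{1/2}/B$, and so

$$E_0(s)\le CB\,(1+s)^{-3/2}. \tag{4.5}$$

Integrate (3.3) over $I=[s,2s+1]\cap[0,t]$, first for $j=0$ and then for $j=1$. Using the Schwarz inequality in time, we find

$$\int_IF_0\le CB\,(1+s)^{-3/2},\qquad\int_IF_1\le CB\,(1+s)^{-1/2}. \tag{4.6}$$

The Schwarz inequality on each such interval, followed by summation, gives

$$\int_0^t\sqrt{F_0}\le C\sqrt B,\qquad\int_0^t\sqrt{F_1}\le C\sqrt B\,(1+t)^{1/4}. \tag{4.7}$$

Finally, the case $j=2$ of (3.3) yields

$$E_2(s)\le C/\eta+CB\,(1+t)^{1/2}\qquad(s\le t). \tag{4.8}$$

Now let $\lambda$ be the reciprocal of an integer $\ge2$, and set

$$\epsilon^2=\frac1{\lambda^3t},\qquad n_0=\lambda^{-5},\qquad\eta^2=\frac{\epsilon^2}{n_0}=\frac{\lambda^2}t. \tag{4.9}$$

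Let $P$ be the projection on configurations with $N\le n_0$ and $|\underline k|\le\epsilon$.

**Lemma 5.** *For each $\lambda$ there are $t_0$ and $M_0$, independent of $B$, with the following property. If $t\ge t_0$, $M\ge M_0$, and (4.4) holds, then*

$$\big\|G^{1/2}P\,[\psi(s)-\psi_R(s)]\big\|^2\le\lambda^5Bt^{-1/2}\qquad(0\le s\le t). \tag{4.10}$$

*Moreover, at some time $s_*\in[(1-\lambda^2)t,\,t]$,*

$$\big\|(G+t)^{1/2}(1-P)\,\psi(s_*)\big\|^2\le C\lambda Bt^{-1/2}, \tag{4.11}$$

*with $C$ independent of $\lambda$.*

*Proof.* Take $2\le n\le n_0$ and $\phi$ as in Lemma 4, and put $\phi_\tau=e^{-(s-\tau)S_R}\phi$. If $M$ is at least the maximal number of legs produced by $K$, then

$$\frac d{d\tau}\langle\phi_\tau+K\phi_\tau,\psi(\tau)\rangle=\langle L^*(\phi_\tau+K\phi_\tau)+S_R\phi_\tau,\psi\rangle+\langle KS_R\phi_\tau,\psi\rangle.$$

We have $\|G^{-1/2}\phi_\tau\|\le1$ and $\|G^{-1/2}S_R\phi_\tau\|\le C\epsilon^2$. Integrating from $0$ to $s$ and using Lemma 4, we obtain

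$$|\langle\phi,\psi(s)-\psi_R(s)\rangle|\le\beta\epsilon\int_0^t\sqrt{F_1}+C'\epsilon\Big[\sup_{[0,t]}\sqrt{E_1}+\int_0^t\big(\sqrt{F_0}+\epsilon^2\sqrt{E_1}\big)\Big].$$

By (4.4) and (4.7), the right side is at most

$$\sqrt B\,\big[C\beta\lambda^{-3/2}t^{-1/4}+C_{\lambda,\beta}\,t^{-1/2}\big]. \tag{4.12}$$

Take the supremum over $\phi$, square, and sum over $n\le n_0$. Choosing first $\beta$ small and then $t_0$ large proves (4.10).

For (4.11), Eq. (4.6) provides a time $s_*$ in the stated interval at which
$$F_1+tF_0\le C\lambda^{-2}Bt^{-3/2}.$$
On configurations with $|\underline k|>\epsilon$ we have $1\le CS/\epsilon^2$. Their contribution to (4.11) is therefore at most $C\epsilon^{-2}(F_1+tF_0)\le C\lambda Bt^{-1/2}$.

The remaining configurations have $|\underline k|\le\epsilon$ and $N>n_0$. There $G\ge N^2/\epsilon^2\ge t$, and for each $i$,

$$\sum_{l\ne i}\frac1{k_l^2+\eta^2}\ge\frac{(N-1)^2}{\epsilon^2+(N-1)\eta^2}\ge\frac{N-1}{2\eta^2}.$$

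Hence $G+t\le C\eta^2W_2/(N+n_*)$. By (4.8), these configurations contribute at most $C\eta^2E_2\le C\lambda Bt^{-1/2}$. ∎

### B. Proof of the Theorem

We first show that (4.4) holds for all times with a fixed $B$. For finite $M$ and $T$, let $B$ be the smallest number $\ge1$ for which it holds on $[0,T]$.

For $t_0\le t\le T$, Lemma 5 and (4.3) give $E_1(s_*)\le(C+C\lambda B)\,t^{-1/2}$. The interval $[s_*,t]$ has length at most $\lambda^2t$. By (3.3), (4.4), and (4.6),

$$E_1(t)-E_1(s_*)\le C\int_{s_*}^t\sqrt{E_1F_0}\le C\lambda Bt^{-1/2}.$$

Thus $(1+t)^{1/2}E_1(t)\le C+C\lambda B$, with $C$ independent of $\lambda$. Fix $\lambda$ so that $C\lambda\le\frac12$. This also fixes $t_0$ and $M_0$.

For $t\le t_0$, Eq. (3.3) gives directly $\sqrt{E_1(t)}\le\sqrt{E_1(0)}+C\sqrt{t_0E_0(0)}$.

Together these bounds imply $B\le C+B/2$. Hence $B\le C$, uniformly in $T$ and in $M\ge M_0$. In particular, $\|\psi(t)\|\le Ct^{-3/4}$ by (4.5).

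We now apply Lemma 5 again, with $B$ fixed and $\lambda$ arbitrarily small. On the range of $P$ we have $G\ge\lambda^3t$. Equations (4.10) and (4.11) therefore give

$$\|P[\psi(s)-\psi_R(s)]\|\le C\lambda t^{-3/4}\quad(s\le t),\qquad\|(1-P)\psi(s_*)\|^2\le C\lambda t^{-3/2}. \tag{4.13}$$

By (4.3), $\|\psi_R(s_*)-\psi_R(t)\|\le C\lambda^2t^{-3/4}$. It follows that $\|P\psi(s_*)-P\psi(t)\|\le C\lambda t^{-3/4}$. Since $\|\psi\|$ is nonincreasing,

$$\|(1-P)\psi(t)\|^2\le\|(1-P)\psi(s_*)\|^2+\|P\psi(s_*)\|^2-\|P\psi(t)\|^2\le C\lambda t^{-3/2}.$$

For $n_0\ge n_f$, Eq. (4.3) also gives $\|(1-P)\psi_R(t)\|^2\le C\lambda^3t^{-3/2}$. Combining these bounds with (4.13), we have

$$\|\psi(t)-\psi_R(t)\|^2\le C\lambda t^{-3/2}$$

for all sufficiently large $t$ and $M$, with thresholds that depend on $\lambda$. Letting $M\to\infty$ proves (4.1), since $\lambda$ is arbitrary.

Because $\mathcal L^*=(-1)^N\mathcal L(-1)^N$, Eq. (4.1) also holds for $\mathcal L^*$. Write
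$$\langle g,e^{t\mathcal L}f\rangle=\langle e^{t\mathcal L^*/2}g,\,e^{t\mathcal L/2}f\rangle,$$
and apply (4.1) and (4.3) to both factors. The result is $\langle g,e^{-tS_R}f\rangle+o(t^{-3/2})$. Components with three or more legs contribute $O(t^{-3})$ to this expression, which proves (4.2). ∎

### C. Time correlation functions and transport coefficients

At $p=0$, the angular average of $|J_{12}|^2=\Pi_{11}\Pi_{22}+\Pi_{12}^2$ is $7/15$, and that of $|J_{10}|^2=\Pi_{11}$ is $2/3$. The corresponding decay rates in (4.2) are $2\nu_Rq^2$ and $(\nu_R+D_R)q^2$.

We use $\int_qe^{-aq^2t}=(4\pi at)^{-3/2}$. The cutoff changes this by an exponentially small amount. Inserting (4.2) in (2.11) and restoring the units gives Eqs. (1.2) and (1.3).

For the memory function, take $p$ along $e_1$ and $z=e_2$, so that $A_+z=-i|p|J_{12}$. With $q'=p-q$, we find

$$\frac{\Sigma(p,t)}{p^2}=\Theta\int_q\big[\Pi_{11}(q)\Pi_{22}(q')+\Pi_{12}(q)\Pi_{12}(q')\big]\,e^{-\nu_R(q^2+q'^2)t}+o(t^{-3/2}), \tag{4.14}$$

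uniformly in $0<|p|<\Lambda$. This is the one-loop self-energy, Eq. (2.8b) of KBS, with renormalized propagators. It gives the leading behavior throughout the scaling regime where $p^2t$ is bounded.

It remains to identify the constants (3.7) with the Green-Kubo coefficients. Let $J$ be $J_{12}$ or $J_{10}$, and take $f=J$. For large $M$, Eq. (3.6) gives

$$\int_0^T dt\,\langle J,\psi\rangle=\langle h,J\rangle-\langle h,\psi(T)\rangle+\int_0^Tdt\,\langle Y,\psi\rangle.$$

By (4.7), the last term is at most $C\|Y\|_-$ in modulus. Let $M\to\infty$, then $T\to\infty$, and then $\|Y\|_-\to0$. This yields

$$\nu_R=\nu+\int_0^\infty dt\,\delta\nu(t),\qquad D_R=D+\int_0^\infty dt\,\delta D(t). \tag{4.15}$$

Evaluating the norms in (3.9), we also have

$$0<\nu_R-\nu\le\frac{7\,\Theta\Lambda}{60\pi^2\nu},\qquad0<D_R-D\le\frac{\Theta\Lambda}{3\pi^2(\nu+D)}. \tag{4.16}$$

The frequency-dependent coefficients are defined by inserting $e^{i\omega t}$ in the integrals (4.15). Since $\int_0^\infty dt\,(e^{i\omega t}-1)\,t^{-3/2}=-2\sqrt\pi\,\sqrt{-i\omega}$, the tails imply

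$$\nu(\omega)=\nu_R-\frac{7\,\Theta\,\sqrt{-i\omega}}{60\pi\,(2\nu_R)^{3/2}}+o(|\omega|^{1/2}), \tag{4.17a}$$

$$D(\omega)=D_R-\frac{\Theta\,\sqrt{-i\omega}}{6\pi\,(\nu_R+D_R)^{3/2}}+o(|\omega|^{1/2}). \tag{4.17b}$$

These establish the nonanalyticities in Eqs. (1.2a) and (2.11a) of KBS for this model, with exact prefactors.

## V. CONCLUSIONS

We have shown that, in three-dimensional incompressible fluctuating hydrodynamics, the leading long-time behavior of multi-mode correlations is that of two independent, renormalized soft modes. The cutoff and the strength of the nonlinearity enter only through $\nu_R$ and $D_R$. The two-mode amplitude in (4.2) is the equilibrium kernel $f_2$ itself, with no vertex correction.

Equation (1.1) thus has the correct exponent at every coupling. Its amplitude is too large by exactly the factor $(\nu_R/\nu)^{3/2}$, which tends to one at weak coupling by (4.16).

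The result has three limitations.

1. It concerns the stochastic equations (2.1). It does not cover a Hamiltonian particle system or the sound modes of a compressible fluid.
2. The remainders come without a rate. We therefore obtain neither the subleading tails nor the nonanalytic wavenumber dependence of the static viscosity.
3. The proof is specific to $d=3$. For $d\le2$, the first integral in (2.7) diverges. For $d\ge4$, the $t^{-1/2}$ error in (4.12) is no longer small compared with the required accuracy $t^{-(d-2)/4}$.

## REFERENCES

1. B. J. Alder and T. E. Wainwright, Phys. Rev. A **1**:18 (1970).
2. J. R. Dorfman and E. G. D. Cohen, Phys. Rev. Lett. **25**:1257 (1970).
3. M. H. Ernst, E. H. Hauge, and J. M. J. van Leeuwen, Phys. Rev. Lett. **25**:1254 (1970); J. Stat. Phys. **15**:7 (1976).
4. T. R. Kirkpatrick, D. Belitz, and J. V. Sengers, *Long-Time Tails, Weak Localization, and Classical and Quantum Critical Behavior*, cond-mat/0110603.
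5. D. Forster, D. R. Nelson, and M. J. Stephen, Phys. Rev. A **16**:732 (1977).
6. P. Kovtun and L. G. Yaffe, Phys. Rev. D **68**:025007 (2003).
7. C. Landim and H.-T. Yau, Probab. Theory Relat. Fields **108**:321 (1997).
8. G. Cannizzaro, M. Gubinelli, and F. Toninelli, Commun. Math. Phys. **405**:89 (2024).
9. S. Kotitsas, M. Romito, Z. Yang, and X. Zhu, arXiv:2512.04567.
10. R. Jin and N. Perkowski, arXiv:2403.04911.
11. G. Cannizzaro, Q. Moulard, and F. Toninelli, arXiv:2501.00344; Q. Moulard, arXiv:2610.18847.
12. E. Janvresse, C. Landim, J. Quastel, and H.-T. Yau, Ann. Probab. **27**:325 (1999).
13. C. Gu and L. Yang, arXiv:2509.20797.
14. G. Basile, C. Bernardin, and S. Olla, Phys. Rev. Lett. **96**:204303 (2006).
15. S. Sethuraman, S. R. S. Varadhan, and H.-T. Yau, Commun. Pure Appl. Math. **53**:972 (2000); T. Komorowski, C. Landim, and S. Olla, *Fluctuations in Markov Processes* (Springer, Berlin 2012).
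16. M. Gubinelli and N. Perkowski, Probab. Theory Relat. Fields **178**:1067 (2020).
17. J. Nash, Amer. J. Math. **80**:931 (1958); M. E. Schonbek, Arch. Rational Mech. Anal. **88**:209 (1985).
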